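\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dens}{dens}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
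\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\Nm}{\mathrm N}
\newcommand{\m}{m^{\mathrm{BMS}}}
\newcommand{\sfp}{\mathsf p}\newcommand{\sfm}{\mathsf m}

\title[Uniform exponential mixing at all levels]{Uniform exponential mixing at all levels for geometrically finite subgroups of $\SO(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma<G=\SO(n,1)^\circ$ be Zariski dense, torsion-free and geometrically finite. We prove that the frame flow on every finite cover of $\Gamma\backslash G$ mixes with error $Ce^{-c\lambda t}$, where $\lambda$ is the spectral gap of the Schreier graph of the cover and $c,C$ do not depend on the cover. We also prove superstrong approximation for arbitrary moduli for finitely generated subgroups of $\GL_N(\Q)$ with almost $\Q$-simple Zariski closure. It follows that if $\Gamma$ has algebraic entries, then all of its congruence covers mix with a single rate and a single constant. This removes from a theorem of Sarkar the square-free hypothesis for $n=3$, the coprimality hypothesis, the hypotheses on the number field and the trace field, and the polynomial loss in the level.
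\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Selberg's $\frac3{16}$ theorem implies that the geodesic flows on the congruence covers of the modular surface are exponentially mixing, with a rate and a constant that are independent of the level. This paper proves the same statement for frame flows on geometrically finite hyperbolic manifolds of any dimension.

Let $n\ge2$, let $G=\SO(n,1)^\circ$, and let $\Gamma<G$ be Zariski dense, torsion-free and geometrically finite. Cusps are allowed but not required. For a subgroup $\Gamma'<\Gamma$ of finite index, the frame flow is the right action of a diagonal subgroup $\{a_t\}$ on $\Gamma'\backslash G$. It preserves the Bowen--Margulis--Sullivan (BMS) measure $\m_{\Gamma'}$, which we always normalize to be a \emph{probability} measure. We write
\[
\Upsilon_{\phi,\psi}(t)=\int_{\Gamma'\backslash G}\phi(xa_t)\psi(x)\,d\m_{\Gamma'}(x)-\m_{\Gamma'}(\phi)\,\m_{\Gamma'}(\psi).
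\]

The study of congruence covers in this setting goes back to Bourgain--Gamburd--Sarnak \cite{BGS11}, who turned expansion of Cayley graphs into a spectral gap for surfaces. When the critical exponent $\delta_\Gamma$ is large, representation theory converts such gaps into uniform mixing: see Mohammadi--Oh \cite{MO15}, Edwards--Oh \cite{EO21}, and also Kelmer--Khalil--Sarkar \cite{KKS26}. For arbitrary $\delta_\Gamma$ one uses transfer operators. Oh--Winter \cite{OW16} treated convex cocompact surfaces, and Sarkar treated convex cocompact manifolds \cite{Sar22} and, recently, manifolds with cusps \cite{Sar26}.

The last paper is our starting point. Its Theorems 1.1 and 1.4 give an error term $C\,\Nm\fq^{C}e^{-\eta t}$ at level $\fq$, when $\Gamma$ lies in an arithmetic lattice and $\fq$ is coprime to a certain ideal. For $n=3$ the level must be square-free and the field must be $\Q$. Over other fields there is an assumption on the trace field of the symbolic coding. We remove all of these restrictions.

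\subsection{Main theorem for congruence covers}
Let $\K\subset\R$ be any number field. Let $\mathbf G<\GL_N$ be a connected $\K$-group with an isogeny onto $\SO(n,1)$ defined over $\R$; for instance, $\mathbf G$ may be an orthogonal group or a spin group. Let $\cO=\cO_\K[1/q_0]$ with $q_0\in\N$, the case of integral entries being $q_0=1$. Suppose that $\Gamma$ is the image of a subgroup $\tilde\Gamma<\mathbf G(\cO)$. For a nonzero ideal $\fq\subset\cO$, let $\Gamma_\fq<\Gamma$ be the image of $\{\gamma\in\tilde\Gamma:\gamma\equiv1\bmod\fq\}$.

\begin{theorem}\label{thm:main}
There exist $\eta,C>0$ such that for every nonzero ideal $\fq\subset\cO$, all $\phi,\psi\in C^1(\Gamma_\fq\backslash G)$ and all $t>0$,
\[
|\Upsilon_{\phi,\psi}(t)|\le Ce^{-\eta t}\|\phi\|_{C^1}\|\psi\|_{C^1}.
\]
\end{theorem}

\begin{remark}
In \cite{Sar26} the BMS measure of the cover has mass $[\Gamma:\Gamma_\fq]$. In that normalization, Theorem~\ref{thm:main} replaces the unspecified power $\Nm\fq^C$ by $[\Gamma:\Gamma_\fq]$. Functions lifted from $\Gamma\backslash G$ show that this factor is best possible. Note also that $\Gamma$ need not lie in a lattice of $G$. We do not obtain a numerical value of $\eta$.
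\end{remark}

Theorem~\ref{thm:main} combines a dynamical theorem with an arithmetic one.

\subsection{Main theorem for arbitrary finite covers}
Fix a finite symmetric generating set $S\ni e$ of $\Gamma$. Say that a unitary representation $(\pi,V)$ of $\Gamma$ \emph{has gap} $\lambda\in(0,2]$ if
\[
\frac1{2\#S}\sum_{s\in S}|\pi(s)v-v|^2\ge\lambda|v|^2\qquad\text{for all }v\in V.
\]
Let $\lambda(\Gamma')$ be the largest gap of $\ell^2_0(\Gamma'\backslash\Gamma)$. For $\Gamma'\ne\Gamma$, this is the first nonzero eigenvalue of the Laplacian of the Schreier graph.

A function $\phi$ on $\Gamma'\backslash G$ is the same thing as a $\Gamma$-equivariant map
\[
\tilde\phi:G\to\ell^2(\Gamma'\backslash\Gamma),\qquad\tilde\phi(g)=(\phi(\gamma g))_{\gamma\in\Gamma'\backslash\Gamma},
\]
where $\Gamma'\backslash\Gamma$ carries the uniform probability measure. Put $\|\phi\|_*=\|\tilde\phi\|_{\Lip}$, where $\|\cdot\|_{\Lip}=\|\cdot\|_\infty+\Lip(\cdot)$. Then $\|\phi\|_*\le\|\phi\|_{C^1}$. The next theorem has no arithmetic hypothesis.

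\begin{theorem}\label{thm:covers}
There exist $c,C>0$, depending only on $\Gamma$ and $S$, such that for every subgroup $\Gamma'<\Gamma$ of finite index, all bounded Lipschitz functions $\phi,\psi$ on $\Gamma'\backslash G$ and all $t>0$,
\[
|\Upsilon_{\phi,\psi}(t)|\le Ce^{-c\lambda(\Gamma')t}\|\phi\|_*\|\psi\|_*.
\]
\end{theorem}

\begin{corollary}\label{cor:iff}
A family of finite covers of $\Gamma\backslash G$ satisfies $|\Upsilon_{\phi,\psi}(t)|\le Ce^{-\eta t}\|\phi\|_*\|\psi\|_*$ with uniform $\eta,C>0$ if and only if $\inf\lambda(\Gamma')>0$, that is, if and only if its Schreier graphs are expanders.
\end{corollary}

\subsection{Superstrong approximation for arbitrary moduli}

\begin{theorem}\label{thm:super}
Let $\Gamma_1<\GL_N(\Z[1/q_0])$ be generated by a finite symmetric set $S_1$. Suppose that the identity component of its Zariski closure is semisimple and almost $\Q$-simple. Then the Cayley graphs of $\Gamma_1\bmod q$ with respect to $S_1$, for all $q\in\N$ coprime to $q_0$, form a family of expanders.
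\end{theorem}

For perfect Zariski closures, expansion is due to Salehi Golsefidy--Varj\'u \cite{SGV12} for square-free $q$, and to Salehi Golsefidy \cite{SG19} for prime powers and for $q$ with bounded exponents. We use the last of these results. Arbitrary $q$ were reached by Bourgain--Varj\'u \cite{BV12} for Zariski dense subgroups of $\SL_N(\Z)$, and by He--de Saxc\'e \cite{HdS24} for subgroups of $\SL_N(\Z)$ with absolutely simple closure. (The abstract of their preprint says $\Q$-simple; that of the published paper says absolutely simple.) Tang--Zhang \cite{TZ} treated $\SL_2\times\SL_2$ and $\mathrm{ASL}_2$. Subgroups of Bianchi groups that contain a suitable Fuchsian group are treated in \cite{FSZ19}, following Varj\'u's argument for the Apollonian group.

The square-free hypothesis in \cite{Sar26} arises because $\SO(3,1)$ is not absolutely simple, and Theorem~\ref{thm:super} covers that case. We do not address general perfect groups.

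\subsection{Proof outline and organization}
\begin{itemize}
\item Section~\ref{sec:prelim} collects the facts that we quote. In Section~\ref{sec:model} we show that a cutoff of the Patterson--Sullivan measure is stationary for a random walk by contractions in $\Gamma$ with an exponential moment. The greedy construction follows Connell--Muchnik \cite{CM07} and Li \cite[Appendix]{LNP21}. We are free to prescribe finitely many steps of the walk, so the return trajectory subgroups of \cite{Sar22,Sar26} are not needed.
\item In Section~\ref{sec:transfer} we state two spectral bounds for transfer operators twisted by a unitary representation, and deduce Theorem~\ref{thm:covers}.
\item In Section~\ref{sec:dolgopyat} we prove these bounds. At low frequencies we use convexity in place of $L^2$-flattening, which avoids any loss in the level. At high frequencies we use Dolgopyat's method \cite{Dol98,SW21}, arranged as an induction on scales as in Dyatlov--Jin \cite{DJ18}. That unitary twists do not disturb the method was observed in \cite{OW16}. As in \cite{LPS25}, bad scales are controlled by large deviations.
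\item Sections~\ref{sec:ring} and~\ref{sec:expansion} prove Theorem~\ref{thm:super} along the lines of \cite{BG08,BV12,HdS24}, and then Theorem~\ref{thm:main}. Where \cite{BV12,HdS24} use equidistribution of random walks on tori, we use an elementary sum-product statement for elements of small height, Proposition~\ref{prop:ring}. Its proof adapts the ratio set argument from sum-product theory in finite fields \cite{BKT04}, and it works in any simple $\Q$-algebra.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Implied constants and the letters $c,C>0$ depend only on $\Gamma$ and $S$ unless stated otherwise, and may change from line to line.

\subsection{M\"obius transformations}
Put $d=n-1$. The group $G$ acts on $\R^d\cup\{\infty\}$ and on the upper half space, with base point $o=(0,1)$. We give $G$ a left invariant metric that is right invariant under the stabilizer of $o$. Write
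\[
\iota(z)=z/|z|^2,\quad n_x(z)=z+x,\quad\bar n_y=\iota n_y\iota,\quad a_t(z)=e^{-t}z,\quad M=\SO(d).
\]
Then $AM$ is the group of orientation preserving linear similarities. Define $\tau:AM\to\R$ by $\tau(a_tM)=t$. We have $h^{-1}\bar n_yh=\bar n_{h^{\mathsf T}y}$ for $h\in AM$.

The \emph{pole} of $g\in G$ is $g^{-1}\infty$. Away from it, $Dg(x)\in AM$, and $|g'(x)|=e^{-\tau(Dg(x))}$ is proportional to $|x-g^{-1}\infty|^{-2}$ (it is constant if $g\infty=\infty$). Comparing values, derivatives and poles gives
\begin{equation}\label{eq:bruhat}
gn_x=n_{gx}\,Dg(x)\,\bar n_y,\qquad y=\iota(x-g^{-1}\infty).
\end{equation}
Since $\bar n_y(z)=z+|z|^2y-2\langle z,y\rangle z+\cdots$, for $|z||y|\le\frac12$ we get
\begin{equation}\label{eq:taylor}
\begin{gathered}
Dg(x+z)=Dg(x)\exp\bigl(\omega(z,y)+O(|z|^2|y|^2)\bigr),\\
\omega(z,y)=2(yz^{\mathsf T}-zy^{\mathsf T})-2\langle z,y\rangle\mathrm{Id}.
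\end{gathered}
\end{equation}
The values of the bilinear map $\omega$ span the Lie algebra of $AM$.

A \emph{sphere} means a $(d-1)$-sphere in $\R^d\cup\{\infty\}$, possibly through $\infty$. The limit set $\Lambda$ is a minimal $\Gamma$-set, and by Zariski density it lies in no sphere.

\subsection{Patterson--Sullivan and Bowen--Margulis--Sullivan measures}
Let $\mu_o$ be the Patterson--Sullivan measure at $o$. It has support $\Lambda$ and no atoms. The measure $d\mu=(1+|x|^2)^{\delta_\Gamma}d\mu_o$ on $\R^d$ satisfies $\mu(\gamma Y)=\int_Y|\gamma'|^{\delta_\Gamma}d\mu$ for $\gamma\in\Gamma$. In the coordinates $(x,\xi,h)=(g0,g\infty,Dg(0))$, the lift $\m$ of $\m_\Gamma$ to $G$ is a constant multiple of
\begin{equation}\label{eq:bms}
|x-\xi|^{-2\delta_\Gamma}\,d\mu(x)\,d\mu(\xi)\,dh.
\end{equation}
Cusp neighborhoods have exponentially small measure (see \cite{SV95,KO21}):
\begin{equation}\label{eq:cusp}
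\m_\Gamma\{\Gamma g:\dist(go,\Gamma o)>r\}\ll e^{-cr}.
\end{equation}
We also use exponential mixing on the base \cite{SW21}, \cite[Theorem 1.1]{LPS25}:
\begin{equation}\label{eq:base}
|\Upsilon_{\phi,\psi}(t)|\ll e^{-ct}\|\phi\|_{\Lip}\|\psi\|_{\Lip}\qquad\text{for functions $\phi,\psi$ on }\Gamma\backslash G.
\end{equation}

\subsection{Recurrence}
Given $D_0>0$, call $j\in\N$ a \emph{return} of $x\in\Lambda\cap\R^d$ if $\dist(n_xa_jo,\Gamma o)\le D_0$.

\begin{lemma}\label{lem:recurrence}
There exist $D_0,c>0$ such that for every ball $Z\subset\R^d$ and $J\in\N$, the set of $x\in\Lambda\cap Z$ with fewer than $cJ$ returns in $[1,J]$ has $\mu$-measure $O_Z(e^{-cJ})$.
\end{lemma}

\begin{proof}
Two rays with the same endpoint that start in a fixed compact set stay within distance $1$ of each other after a bounded time, up to a bounded time shift. If $\Gamma$ is convex cocompact, it follows that every $j\ge j_Z$ is a return. In general, finitely many $\Gamma$-translates of any open set meeting $\Lambda$ cover $\Lambda$. So it suffices to prove the estimate for one bounded open set meeting $\Lambda$, in any one system of upper half space coordinates.

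Suppose $\Gamma$ has cusps. By Li--Pan \cite[Proposition 4.1]{LP23}, in suitable coordinates there are a bounded convex open set $\Delta_0$ of positive measure and elements $\gamma_i\in\Gamma$ with the following properties. The sets $\gamma_i\Delta_0\subset\Delta_0$ are disjoint and have full measure in $\Delta_0$. On $\Delta_0$ we have $|\gamma_i'|\le\theta_0<1$ and $|\nabla\log|\gamma_i'||\le C$. Finally, $\sum_i\mu(\gamma_i\Delta_0)(\sup_{\Delta_0}|\gamma_i'|)^{-\epsilon}<\infty$ for some $\epsilon>0$.

For each $k$, almost every $x\in\Delta_0$ is $\gamma x'$ with $x'\in\Delta_0$ and $\gamma=\gamma_{i_1}\cdots\gamma_{i_k}$. Put $R_k(x)=-\log|\gamma'(x')|$. By the chain rule, $\nabla\log|\gamma'|$ is bounded on $\Delta_0$ uniformly in $\gamma$, so the pole of $\gamma$ stays away from $\Delta_0$. By \eqref{eq:bruhat}, $n_xa_{R_k(x)}o$ is within bounded distance of $\gamma o$.

Bounded distortion gives $\mu(\gamma\Delta_0)\le C^k\prod_l\mu(\gamma_{i_l}\Delta_0)$, and hence $\int_{\Delta_0}e^{\epsilon R_k}d\mu\le C^k$. Take $k=\lfloor c'J\rfloor$ with $c'$ small. Outside a set of measure $O(e^{-cJ})$, the times $R_1,\dots,R_k$ lie in $[0,J]$. Their gaps are at least $-\log\theta_0$, so rounding them gives $\gg J$ returns.
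\end{proof}

\section{Symbolic model}\label{sec:model}

After conjugating $\Gamma$, we assume that it contains an element $\alpha\in AM$ with $\tau(\alpha)>0$. In particular $0,\infty\in\Lambda$. For a closed ball $Z\subset\R^d$ centered on $\Lambda$, let $rZ$ be its dilate about its center, let $w_Z(x)$ be the distance from $x$ to $\R^d\smallsetminus Z$, and let $\nu_Z$ be the probability measure proportional to $w_Z\mu$. Let $B$ be the closed unit ball, $\nu=\nu_B$, and $\|g'\|=\sup_B|g'|$.

\begin{proposition}\label{prop:model}
There exist a probability measure $\sfp$ on $\Gamma$, a finite set $\cF\subset\supp\sfp$, $N_0\in\N$ and $\epsilon_0>0$ such that:
\begin{enumerate}
\item $\gamma(2B)\subset B$ for all $\gamma\in\supp\sfp$;
\item $\nu=\sum_\gamma\sfp(\gamma)\gamma_*\nu$;
\item $\sum_\gamma\sfp(\gamma)\|\gamma'\|^{-\epsilon_0}<\infty$;
\item $\cF\supset\alpha^{N_0}S\alpha^{N_0}$, and neither $\{\gamma0:\gamma\in\cF\}$ nor $\{\gamma^{-1}\infty:\gamma\in\cF\}$ lies in a sphere.
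\end{enumerate}
\end{proposition}

\begin{proof}
The orbits $\Gamma0$ and $\Gamma\infty$ are dense in $\Lambda$. So there is a finite symmetric set $S'\supset S$ such that neither $S'0$ nor $S'\infty$ lies in a sphere. No $s\in\Gamma$ maps $0$ to $\infty$: by discreteness it would reverse the axis of $\alpha$, and so have finite order. Thus for large $N_0$ every element of $\cF=\alpha^{N_0}S'\alpha^{N_0}$ maps $3B$ into $\frac12B$, and (4) holds.

\emph{Step 1: Pieces.} The set $\{g:\dist(go,o)\le D_0,\ g0\in\Lambda\}$ is compact. Each of its elements has a $\Gamma$-translate $g$ with $g0\ne\infty$, and then a small ball $Z$ centered at $g0$ has $g\infty\notin3Z$. By compactness there are a finite family $\mathcal B\ni B$ of balls centered on $\Lambda$ and a compact set $\mathcal K\subset G$ with the following property. If $j$ is a return of $x$, then $n_xa_j=\gamma g$ with $\gamma\in\Gamma$, $g\in\mathcal K$, $g0\in\frac12Z$ and $g\infty\notin3Z$ for some $Z\in\mathcal B$.

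A \emph{piece} is a pair $(\gamma,Z)\in\Gamma\times\mathcal B$ with $\gamma^{-1}\infty\notin3Z$, and its \emph{size} is $\varrho=\diam\gamma Z$. The map $\gamma$ has bounded distortion on $2Z$, so $\diam\gamma(2Z)\ll\varrho$. The density of $\gamma_*\nu_Z$ with respect to $\mu$ is proportional to $(w_Z\circ\gamma^{-1})|(\gamma^{-1})'|^{\delta_\Gamma}$. Hence it is a multiple of a function $b$, supported in $\gamma Z$, such that
\[
0\le b\le1,\qquad\Lip(b)\ll\varrho^{-1},\qquad b\gg1\ \text{ on }\gamma(\tfrac12Z).
\]
By the previous paragraph, each return $j$ of $x$ provides a piece of size $\asymp e^{-j}$ with $x\in\gamma(\frac12Z)$. There is $c_1>0$ such that its function $b$ is $\gg1$ within distance $c_1e^{-j}$ of $x$.

\emph{Step 2: Greedy decomposition.} Fix $Z_0\in\mathcal B$ and put $w=w_{Z_0}$. We prescribe some pieces $(\gamma,B)$ with $\gamma(3B)\subset\frac12Z_0$. If $Z_0=B$, we take all $\gamma\in\cF$. Otherwise we take one $\gamma=s\alpha^{i}$, with $s0$ near the center of $Z_0$ and $i$ large. Subtract small positive multiples of their functions $b$ from $w$. The remainder is $f_{j_0}w$, where $f_{j_0}:Z_0\to[\frac12,1]$ and the index $j_0$ is so large that $\Lip(\log f_{j_0})\le e^{j_0}$.

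Suppose $f_j>0$ has been defined, with $\Lip(\log f_j)\le e^j$. Let
\[
Y_j=\{x\in\Lambda\cap Z_0:\ j\text{ is a return of }x,\ w(x)\ge C_1e^{-j}\}.
\]
Here $C_1$ is so large that, for the piece attached to $x\in Y_j$, we have $\frac12w(x)\le w\le2w(x)$ on $\gamma(2Z)$. In particular $\gamma(2Z)\subset Z_0$. Choose a maximal $c_1e^{-j}$-separated set $\{x_i\}\subset Y_j$, with associated functions $b_i$, and put
\[
u_j=\sum_i\frac{f_j(x_i)w(x_i)}{f_jw}\,b_i,\qquad f_{j+1}=(1-\epsilon u_j)f_j.
\]
The supports of the $b_i$ have bounded overlap, and on each of them $\log(f_jw)$ is $O(e^j)$-Lipschitz. So $0\le u_j\ll1$, $\Lip(u_j)\ll e^j$, and $u_j\gg1$ on $Y_j$. For a small $\epsilon>0$ independent of $j$, we get $f_{j+1}>0$ and $\Lip(\log f_{j+1})\le(1+C\epsilon)e^j\le e^{j+1}$. This continues the induction.

Let $c$ be as in Lemma~\ref{lem:recurrence} and let $J$ be large. If $x$ has at least $cJ$ returns in $[1,J]$ and $w(x)\ge C_1e^{-cJ/2}$, then $x\in Y_j$ for at least $cJ/2-1$ indices $j\in[j_0,J)$. So $f_J(x)$ is exponentially small. The other points contribute $O(e^{-cJ/2})$ to $\int f_Jw\,d\mu$. Hence this integral decays exponentially in $J$.

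Each $(f_j-f_{j+1})w\mu$ is a nonnegative combination of measures $\gamma_*\nu_Z$ for pieces of size $\asymp e^{-j}$. Summing over $j$ gives
\begin{equation}\label{eq:markov}
\nu_{Z_0}=\sum_{(\gamma,Z)}\sfp_{Z_0}(\gamma,Z)\,\gamma_*\nu_Z,\qquad\sum_{(\gamma,Z)}\sfp_{Z_0}(\gamma,Z)\bigl(\inf_Z|\gamma'|\bigr)^{-\epsilon_0}<\infty
\end{equation}
for small $\epsilon_0$. Here $\sfp_{Z_0}$ is a probability measure on the pieces with $\gamma(2Z)\subset Z_0$, and it charges the prescribed pieces.

\emph{Step 3: First return to $B$.} Consider the part of the second sum in \eqref{eq:markov} with $Z\ne B$. As $\epsilon_0\to0$ it tends to a limit less than $1$, because of the prescribed pieces. Fix $\epsilon_0$ so that it is less than $1$ for every $Z_0\in\mathcal B$. Start from \eqref{eq:markov} for $Z_0=B$, and substitute \eqref{eq:markov} repeatedly into every term with $Z\ne B$. The mass of the unfinished terms decays geometrically, so in the limit we obtain (1) and (2), with $\cF\subset\supp\sfp$. The infima of derivatives are supermultiplicative, so the sum in (3) is bounded by a convergent geometric series.
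\end{proof}

A \emph{letter} is an element of $\supp\sfp$, and random letters have law $\sfp$. A \emph{word} is a finite sequence of letters. We use the same symbol for a word and its product, and write $|g|$ for the number of letters. Put
\[
\alpha_0=\alpha^{2N_0}\in\cF\cap AM,\qquad p_0=\min_\cF\sfp,\qquad\theta=\tfrac23,\qquad\ell(g)=-\log\|g'\|.
\]
Comparing the hyperbolic metrics of the balls $\gamma(2B)\subset B$ shows that $\|\gamma'\|\le\theta$ for every letter $\gamma$. Every word $g$ has its pole outside $2B$, so $\inf_B|g'|\ge\|g'\|/9$. Hence for words $g,h$,
\begin{equation}\label{eq:additive}
\ell(g)+\ell(h)\le\ell(gh)\le\ell(g)+\ell(h)+\log9.
\end{equation}
By (2), $\nu$ is the law of $\lim_k\gamma_1\cdots\gamma_k0$ for independent random letters $\gamma_i$.

\section{Twisted transfer operators with holonomy}\label{sec:transfer}

Let $(\pi,V)$ be a finite dimensional unitary representation of $\Gamma$, and let $(\sigma,W)$ be an irreducible unitary representation of $AM$. Fix an invariant inner product on the Lie algebra of $A\times M$, with orthonormal basis $\{Z_i\}$. Define $\|\sigma\|$ by the Casimir identity
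\begin{equation}\label{eq:casimir}
\sum_i|d\sigma(Z_i)v|^2=\|\sigma\|^2|v|^2,\qquad v\in V\otimes W.
\end{equation}
We scale the inner product so that $\|\sigma\|\le1$ holds only for the characters $\sigma=e^{ib\tau}$ with $|b|\le1$, and so that $\|e^{ib\tau}\|=|b|$.

For a word $g$ and a Lipschitz function $H:B\to V\otimes W$, define
\[
T_gH(x)=\bigl(\pi(g)\otimes\sigma(Dg(x))\bigr)^{-1}H(gx),\qquad\cM=\cM_{\pi,\sigma}=\sum_\gamma\sfp(\gamma)T_\gamma.
\]
Then $T_gT_h=T_{hg}$, so $\cM^k=\E\,T_g$ for a word $g$ of $k$ independent random letters. The following two bounds are proved in Section~\ref{sec:dolgopyat}.

\begin{theorem}\label{thm:low}
If $\pi$ has gap $\lambda$ and $\|\sigma\|\le1$, then for all $k\ge0$,
\[
\|\cM^kH\|_\infty\le Ce^{-c(\lambda+\|\sigma\|^2)k}\|H\|_{\Lip}.
\]
\end{theorem}

\begin{theorem}\label{thm:high}
If $\pi$ is arbitrary and $\|\sigma\|\ge1$, then for all $k\ge0$,
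\[
\|\cM^kH\|_\infty\le C\|\sigma\|^Ce^{-ck}\|H\|_{\Lip}.
\]
\end{theorem}

\subsection{Expanding horospheres}
Put $\chi(s)=\min\{1,\max\{0,s\}\}$.

\begin{proposition}\label{prop:horo}
Suppose $\pi$ has gap $\lambda$. Let $\phi:G\to V$ satisfy $\phi(\gamma g)=\pi(\gamma)\phi(g)$, and let $F:B\to V$. Then for all $h\in AM$,
\[
\Bigl|\int\langle\phi(n_xh),F(x)\rangle\,d\nu(x)\Bigr|\ll e^{-c\lambda\tau(h)}\|\phi\|_{\Lip}\|F\|_{\Lip}.
\]
\end{proposition}

\begin{proof}
After translating $\phi$ on the right by an element of $M$, we may assume $h=a_t$. We may also assume that $t$ is large and that both norms equal $1$. Let $\gamma_1,\gamma_2,\dots$ be independent random letters, and put
\[
g_k=\gamma_1\cdots\gamma_k,\quad x_k=\lim_j\gamma_{k+1}\cdots\gamma_j0,\quad h_k=Dg_k(x_k),\quad\tau_k=\tau(h_k).
\]
Then $x_0=g_kx_k$ has law $\nu$. The increments $r_k=\tau_{k+1}-\tau_k=-\log|\gamma_{k+1}'(x_{k+1})|$ are identically distributed and at least $\log\frac32$. The pair $(x_k,r_k)$ is independent of $g_k$.

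\emph{Step 1: Renewal decomposition.} The weights $W_k=\chi(\frac t2-\tau_k)-\chi(\frac t2-\tau_{k+1})$ are nonnegative and sum to $1$. By \eqref{eq:bruhat},
\[
n_{x_0}a_t=g_kn_{x_k}h_k^{-1}a_t\,\bar n_{y},\qquad|y|\le e^{\tau_k-t}.
\]
If $W_k\ne0$ then $\tau_k<t/2$. So the integral equals $\sum_kP_k+O(e^{-t/2})$, where
\[
P_k=\E\bigl[W_k\bigl\langle\phi(n_{x_k}a_th_k^{-1}),\pi(g_k)^{-1}F(g_kx_k)\bigr\rangle\bigr].
\]

\emph{Step 2: One term.} We claim that for $k\ge1$,
\begin{equation}\label{eq:oneterm}
|P_k|\ll k^{-1/2}e^{-c_2\lambda k}.
\end{equation}
Condition on $x_k=x$ and $r_k=r$. The expectation becomes $\int_{AM}\langle\Phi,d\Theta\rangle$, where
\begin{align*}
\Phi(h)&=\bigl(\chi(\tfrac t2+\tau(h))-\chi(\tfrac t2+\tau(h)-r)\bigr)\phi(n_xa_th),\\
\Theta&=\E\bigl[\pi(g_k)^{-1}F(g_kx)\,\delta_{Dg_k(x)^{-1}}\bigr].
\end{align*}
The function $\Phi$ has Lipschitz norm $O(1)$ and support of measure $O(1+r)$. The $V$-valued measure $\Theta$ has total variation at most $1$. Its Fourier transform $\hat\Theta(\sigma)=\int d\Theta(h)\otimes\sigma(h)$ sends $w\in W$ to $\cM^k(F\otimes w)(x)$.

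Let $\Phi_\epsilon$ be the convolution of $\Phi$ with a smooth bump at scale $\epsilon\le1$, and let $\Delta\ge0$ be the Laplacian of $AM$. Then
\[
\|\Phi-\Phi_\epsilon\|_\infty\ll\epsilon,\qquad\|\Phi_\epsilon\|_1\ll1+r,\qquad\|(1+\Delta)^j\Phi_\epsilon\|_2\ll_j(1+r)\epsilon^{-2j}.
\]
By Fourier inversion, $\int\langle\Phi_\epsilon,d\Theta\rangle=\int\langle\hat\Phi_\epsilon(\sigma),\hat\Theta(\sigma)\rangle_{\mathrm{HS}}\,d\sigma$, where $d\sigma$ is the Plancherel measure. By Theorem~\ref{thm:low}, the range $\|\sigma\|\le1$ contributes
\[
\ll(1+r)\int_{-1}^1e^{-c(\lambda+b^2)k}\,db\ll(1+r)k^{-1/2}e^{-c\lambda k}.
\]
Both $\dim\sigma$ and the Plancherel measure grow polynomially in $\|\sigma\|$. So for a fixed large $j$, Cauchy--Schwarz and Theorem~\ref{thm:high} bound the remaining range by $O((1+r)\epsilon^{-2j}e^{-ck})$. Taking $\epsilon=e^{-ck/4j}$ and averaging over $(x,r)$ proves \eqref{eq:oneterm}.

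\emph{Step 3: Summation.} We have $|P_k|\le\E W_k$, and
\[
\sum_{k<j}\E W_k\le\mathbb P(\tau_j>\tfrac t2-1),\qquad\sum_{k\ge j}\E W_k\le\mathbb P(\tau_j<\tfrac t2).
\]
Since $\E e^{\epsilon_0\tau_j}\le C^j$, the terms with $k\le c_3t$ contribute $O(e^{-c_3t})$ if $c_3$ is small.

Next, $\E\tau_j=j\,\E r_0$ and $\tau_j=\ell(g_j)+O(1)$. By \eqref{eq:additive}, replacing one letter $\gamma$ of $g_j$ by $\tilde\gamma$ changes $\ell(g_j)$ by at most $\ell(\gamma)+\ell(\tilde\gamma)+2\log9$. The Efron--Stein inequality therefore gives $\operatorname{Var}\tau_j\ll j$. By Chebyshev's inequality, for any $u\ge1$ the terms with $|k-t/(2\E r_0)|>u\sqrt t$ contribute $O(1/u)$.

By \eqref{eq:oneterm}, the remaining $O(u\sqrt t)$ terms contribute $O(ue^{-c_2c_3\lambda t})$. Take $u=e^{c_2c_3\lambda t/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:covers}}
Split $\tilde\phi$ and $\tilde\psi$ according to $\ell^2(\Gamma'\backslash\Gamma)=\mathbb C\oplus\ell^2_0(\Gamma'\backslash\Gamma)$. The first components are handled by \eqref{eq:base}. So it suffices to show that
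\begin{equation}\label{eq:twisted}
\int_{\Gamma\backslash G}\langle\phi(ga_t),\psi(g)\rangle\,d\m_\Gamma\ll e^{-c\lambda t}
\end{equation}
whenever $\pi$ has gap $\lambda$ and $\phi,\psi:G\to V$ are equivariant with Lipschitz norm $1$.

Let $r\ge1$. Finitely many $\Gamma$-translates of $\frac12B$ cover $\Lambda$. So there is $C_2$ such that every $g\in\supp\m$ with $\dist(go,\Gamma o)\le r$ has a $\Gamma$-translate with $g0\in\frac12B$ and $\dist(go,o)\le r+C_2$. Define
\[
\chi_r(g)=\chi\bigl(r+C_2+1-\dist(go,o)\bigr),\qquad\Sigma(g)=\sum_{\gamma\in\Gamma}w_B(\gamma g0)\chi_r(\gamma g),
\]
and $\psi_r=\chi_r\psi/\max\{\Sigma,\frac12\}$. The sum has $e^{O(r)}$ nonzero terms, each of Lipschitz norm $e^{O(r)}$, so $\|\psi_r\|_{\Lip}\le e^{O(r)}$. By unfolding and \eqref{eq:cusp}, the integral in \eqref{eq:twisted} equals
\[
\int_G\langle\phi(ga_t),\psi_r(g)\rangle\,w_B(g0)\,d\m(g)+O(e^{-cr}).
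\]

In the coordinates of \eqref{eq:bms} we have $g=n_xh\bar n_y$ with $y=\iota(h^{-1}(\xi-x))$. Where the integrand is nonzero, $x\in B$, $|\tau(h)|\ll r$, and both $|y|$ and $|x-\xi|^{-1}$ are at most $e^{O(r)}$. Replacing $\phi(ga_t)$ by $\phi(n_xha_t)$ therefore costs $e^{O(r)-t}$. Integration in $\xi$ then leaves a constant multiple of
\[
\int_{|\tau(h)|\ll r}\int\langle\phi(n_xha_t),F_h(x)\rangle\,d\nu(x)\,dh,\qquad F_h(x)=\int\psi_r(g)\frac{(1+|\xi|^2)^{\delta_\Gamma}}{|x-\xi|^{2\delta_\Gamma}}\,d\mu_o(\xi).
\]
The same bounds give $\|F_h\|_{\Lip}\le e^{O(r)}$ on $B$. By Proposition~\ref{prop:horo}, the total is $\ll e^{-cr}+e^{O(r)-c\lambda t}$. Taking $r=1+c'\lambda t$ with $c'$ small proves \eqref{eq:twisted}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
One direction is Theorem~\ref{thm:covers}. For the other, suppose $\lambda(\Gamma_i)\to0$ within the family, and let $f_i\in\ell^2_0(\Gamma_i\backslash\Gamma)$ be corresponding real unit eigenvectors. Fix $\zeta\in C^1_c(G)$ with $\zeta\ge0$ and $\m(\zeta)=1$. Define $\phi_i$ by $\tilde\phi_i(g)=\sum_\gamma\zeta(\gamma^{-1}g)\pi(\gamma)f_i$. Then $\phi_i$ has mean zero, $\|\phi_i\|_*\ll1$, and
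\[
\Upsilon_{\phi_i,\phi_i}(t)=\sum_\gamma\langle\pi(\gamma)f_i,f_i\rangle\int_G\zeta(\gamma^{-1}ga_t)\zeta(g)\,d\m(g).
\]
For fixed $t$ the sum is finite, and each inner product tends to $1$ as $i\to\infty$. By \eqref{eq:base}, the limit of the sum tends to $1$ as $t\to\infty$. So no uniform decay is possible.
\end{proof}

\section{Proof of the spectral bounds via Dolgopyat's method}\label{sec:dolgopyat}

By \eqref{eq:taylor}, there is $C_0\ge1$ such that $Du:B\to AM$ is $C_0$-Lipschitz for every word $u$. Let $L>0$ satisfy $L\ge12C_0\|\sigma\|$. For a word $g$, define the seminorm
\[
\cN(H,g)=\max\Bigl\{\sup_{gB}|H|,\ L^{-1}\Lip(H|_{gB})\Bigr\}.
\]
For a nonempty word $u$ we have
\begin{equation}\label{eq:LY}
\Lip(T_uH|_{gB})\le C_0\|\sigma\|\sup_{ugB}|H|+\theta^{|u|}\Lip(H|_{ugB})\le\tfrac34L\,\cN(H,ug).
\end{equation}
Consequently, for all words $u,g$,
\begin{equation}\label{eq:trivial}
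\cN(T_uH,g)\le\cN(H,ug),\qquad\cN(H,gu)\le\cN(H,g).
\end{equation}
In particular $\cM$ does not increase $\cN(\cdot,e)$.

\subsection{Cancellation at one scale}

\begin{lemma}\label{lem:cancel}
There exist $m_0\in\N$ and $\varepsilon,c_0\in(0,1)$ with the following property. Let $L=12C_0\|\sigma\|>0$, let $g$ be a word with $(1+\|\sigma\|)\|g'\|\le\varepsilon$, and put $\kappa=\|\sigma\|\|g'\|$. Let $u$ be a random nonempty word which takes each of the values $u_\gamma=\alpha_0^{m_0-1}\gamma$, $\gamma\in\cF$, with probability at least $p_0^{m_0}$. Let $H=\E\,T_uH_u$, where the $H_u$ have uniformly bounded Lipschitz norms. Then for some $\beta\in\cF$,
\[
\cN(H,g\beta\alpha_0^{m_0-1})^2\le(1-c_0\kappa^2)\,\E\,\cN(H_u,ug)^2.
\]
\end{lemma}

\begin{proof}
Implied constants in this proof do not depend on $m_0$ or $\varepsilon$. For $\beta,\gamma\in\cF$ put
\[
x_0=g0,\qquad z_\beta=g\beta0-x_0,\qquad y_\gamma=\iota(x_0-\gamma^{-1}\infty).
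\]
The configurations $\{z_\beta/\|g'\|\}$ and $\{y_\gamma\}$ are M\"obius images of the two sets in Proposition~\ref{prop:model}(4), so neither lies in an affine hyperplane. They range over compact families of such images. Indeed, $x_0\in B$, and by \eqref{eq:bruhat} we have $z_\beta/\|g'\|=h\bar n_y(\beta0)$ with $|\tau(h)|\le\log9$ and $|y|\le\frac12$. Since $\omega$ is bilinear and its values span, every $Z_i$ is a linear combination with bounded coefficients of the vectors
\begin{equation}\label{eq:span}
\|g'\|^{-1}\omega(z_\beta-z_{\tilde\beta},\,y_\gamma-y_{\tilde\gamma}),\qquad\beta,\tilde\beta,\gamma,\tilde\gamma\in\cF.
\end{equation}

Take $c_0=p_0^{m_0}\theta^{2m_0}\le\frac14$, normalize $\E\,\cN(H_u,ug)^2=1$, and suppose that the conclusion fails. By \eqref{eq:LY}, the Lipschitz part of the seminorm on the left is at most $\frac34$. So for each $\beta$ there is $x_\beta\in g\beta\alpha_0^{m_0-1}B$ with $1\ge|H(x_\beta)|^2>1-c_0\kappa^2$. It follows that
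\[
\E|T_uH_u(x_\beta)-H(x_\beta)|^2+\E\bigl[\cN(H_u,ug)^2-|T_uH_u(x_\beta)|^2\bigr]<c_0\kappa^2.
\]
Both integrands are nonnegative. Hence for $u=u_\gamma$,
\[
|T_uH_u(x_\beta)-H(x_\beta)|\le\theta^{m_0}\kappa,\qquad\cN(H_u,ug)\ll1.
\]
The second bound gives $|H_u(ux_\beta)-H_u(ux_0)|\ll\theta^{m_0}\kappa$.

Since $\alpha_0$ fixes $0$ and $\infty$, we have $x_\beta-x_0=z_\beta+O(\theta^{m_0}\|g'\|)$, and $u_\gamma$ has the same pole as $\gamma$. Put $v_\gamma=T_{u_\gamma}H_{u_\gamma}(x_0)$. Applying \eqref{eq:taylor} to $u_\gamma$ at $x_0$, and using $\kappa,\|g'\|\le\varepsilon$, we obtain
\[
H(x_\beta)=v_\gamma-d\sigma(\omega(z_\beta,y_\gamma))v_\gamma+O\bigl((\varepsilon+\theta^{m_0})\kappa\bigr).
\]
In particular all $v_\gamma$ are within $O(\kappa)$ of a single vector $v$ with $|v|\ge\frac12$, namely one of the $H(x_\beta)$. So we may replace $v_\gamma$ by $v$ in the middle term. Taking differences in $\beta$ and then in $\gamma$ gives
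\[
\bigl|d\sigma\bigl(\omega(z_\beta-z_{\tilde\beta},y_\gamma-y_{\tilde\gamma})\bigr)v\bigr|\ll(\varepsilon+\theta^{m_0})\kappa.
\]
By \eqref{eq:span}, $|d\sigma(Z_i)v|\ll(\varepsilon+\theta^{m_0})\|\sigma\|$ for all $i$. For small $\varepsilon$ and large $m_0$ this contradicts \eqref{eq:casimir}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:low}}
Take $L=12C_0\max\{\|\sigma\|,c_1\sqrt\lambda\}$, with $c_1>0$ small. We claim that there is a bounded $k_0$ such that
\begin{equation}\label{eq:lowstep}
\cN(\cM^{k_0}H,e)\le(1-cL^2)\cN(H,e).
\end{equation}
Normalize $\cN(H,e)=1$.

Suppose first that $\|\sigma\|\le c_1\sqrt\lambda$, and take $k_0=1$. By \eqref{eq:LY} we need only bound $|\cM H(x)|$. If $|H(0)|\le\frac12$, then $\|H\|_\infty\le\frac34$ and we are done. Otherwise put $v=\pi(\alpha^{-N_0})H(0)$. The representation $\pi\otimes\mathrm{Id}_W$ has gap $\lambda$, so for some $s\in S$,
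\[
|\pi(\alpha^{N_0}s\alpha^{N_0})^{-1}H(0)-\pi(\alpha_0)^{-1}H(0)|=|\pi(s)^{-1}v-v|\ge\tfrac12\sqrt\lambda.
\]
For $\gamma\in\cF$ and $x\in B$ we have $T_\gamma H(x)=\pi(\gamma)^{-1}H(0)+O(c_1\sqrt\lambda)$. So if $c_1$ is small, the random vector $T_\gamma H(x)$ has variance $\gg\lambda$. Thus $|\cM H(x)|^2\le1-c\lambda$.

Suppose next that $c_1\sqrt\lambda<\|\sigma\|\le1$. Fix $i$ such that $g=\alpha_0^i$ has $2\|g'\|\le\varepsilon$. Apply Lemma~\ref{lem:cancel} with $H_u=H$, where $u$ consists of $m_0$ random letters. It gives a word $g_1$ of $i+m_0$ letters from $\cF$ with $\cN(\cM^{m_0}H,g_1)\le1-c\|\sigma\|^2$. By \eqref{eq:trivial}, $\cN(\cM^{i+2m_0}H,e)\le1-cp_0^{i+m_0}\|\sigma\|^2$. This proves \eqref{eq:lowstep}.

Finally, let $j\ge1$ be least with $\theta^j\le L$. The first inequality of \eqref{eq:LY} gives $\cN(\cM^jH,e)\le\|H\|_{\Lip}$. Since $jL^2\ll1$ and $L^2\asymp\lambda+\|\sigma\|^2$, iterating \eqref{eq:lowstep} proves the theorem.\qed

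\subsection{Proof of Theorem~\ref{thm:high}}
Take $L=12C_0\|\sigma\|$ and suppose $\cN(H,e)\le1$. Let $R$ be a large integer, independent of $\pi$ and $\sigma$. We require in particular that $\ell(u)+\log9<R$ for all words $u$ of $m_0$ letters from $\cF$. Put
\[
m=\Bigl\lceil\frac1{2R}\log\frac{1+\|\sigma\|}\varepsilon\Bigr\rceil,\qquad k=6(m+1)R.
\]

Let $\beta_1,\beta_2,\dots$ and $\gamma_1,\gamma_2,\dots$ be independent random letters. For $0\le l\le m+1$, let $I_l$ be the shortest word $\beta_1\cdots\beta_i$ with $\ell\ge2lR$, and let $J_l$ be the shortest word $\gamma_i\cdots\gamma_1$ with $\ell\ge2lR$. These words have at most $k$ letters, and $I_0=J_0=e$. Let $A_l$ and $A_l'$ be the indicators of the events $\ell(I_l)>(2l+1)R$ and $\ell(J_l)>(2l+1)R$.

For a word $J$ with $|J|\le k$, put $H_J=\cM^{k-|J|}H$. Suppose that $u$ is formed by adding random letters on the left until a stopping time, with $|uJ|\le k$. Iterating $H_J=\E\,T_\gamma H_{\gamma J}$ and using \eqref{eq:trivial}, we get
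\begin{equation}\label{eq:stop}
H_J=\E\,T_uH_{uJ},\qquad\cN(H_J,g)^2\le\E\,\cN(H_{uJ},ug)^2.
\end{equation}
Define
\[
X_l=\cN(H_{J_{m+1-l}},J_{m+1-l}I_l)^2.
\]
Thus $X_0\le1$ and $X_{m+1}=\cN(\cM^kH,I_{m+1})^2$. We claim that there is $c_R\in(0,1)$ such that for $0\le l\le m$,
\begin{equation}\label{eq:scale}
\E[X_{l+1}\mid I_l,J_{m-l}]\le e^{-c_R(1-A_l-A'_{m-l})}\,\E[X_l\mid I_l,J_{m-l}].
\end{equation}

Fix $I=I_l$ and $J=J_{m-l}$, put $g=JI$, and let $\Xi$ be the conditional expectation on the right. By \eqref{eq:trivial} and \eqref{eq:stop}, $X_{l+1}\le\cN(H_J,g)^2\le\Xi$. This proves \eqref{eq:scale} unless $A_l=A'_{m-l}=0$.

In that case \eqref{eq:additive} gives $(1+\|\sigma\|)\|g'\|\le\varepsilon$ and $\kappa=\|\sigma\|\|g'\|\ge\varepsilon e^{-4R}/18$. Extend $J$ on the left until either one of the words $u_\gamma$ has been read or $J_{m-l+1}$ is reached, and call the extension $u$. By the choice of $R$, this $u$ satisfies the hypothesis of Lemma~\ref{lem:cancel}. The lemma and \eqref{eq:stop} give $\beta\in\cF$ with
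\[
\cN(H_J,g\beta\alpha_0^{m_0-1})^2\le(1-c_0\kappa^2)\Xi.
\]
Again by the choice of $R$, the word $I_{l+1}$ begins with $I\beta\alpha_0^{m_0-1}$ with conditional probability at least $p_0^{m_0}$. This proves \eqref{eq:scale}.

Multiply \eqref{eq:scale} by $\exp\bigl(-c_R\sum_{i\le l}A_i+c_R\sum_{i<m-l}A_i'\bigr)$, which is determined by the words $I_l$ and $J_{m-l}$, and take expectations. The resulting inequalities chain together. With $A=\sum_{l\le m}A_l$ and $A'=\sum_{l\le m}A_l'$, they give
\begin{equation}\label{eq:chain}
\E\bigl[X_{m+1}e^{-c_RA}\bigr]\le e^{-c_R(m+1)}\,\E\,e^{c_RA'}.
\end{equation}

The letter $\beta_i$ increases $\ell$ by at most $r_i=\ell(\beta_i)+\log9$. Consider the indices $l$ with $I_l=\beta_1\cdots\beta_i$ and $A_l=1$. There are none if $r_i\le R$, and at most $r_i/R$ otherwise. By Proposition~\ref{prop:model}(3), for large $R$,
\[
\E\,e^{A}\le\bigl(1+\E[e^{r_1/R};\,r_1>R]\bigr)^k\le\exp\bigl(Cke^{-\epsilon_0R/2}\bigr)\le e^{(m+1)/4}.
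\]
By Jensen's inequality $\E e^{c_RA}\le e^{c_R(m+1)/4}$, and the same holds for $A'$. Now \eqref{eq:trivial}, Cauchy--Schwarz and \eqref{eq:chain} give
\[
\cN(\cM^{2k}H,e)\le\E\,\cN(\cM^kH,\beta_1\cdots\beta_k)\le\E X_{m+1}^{1/2}\le e^{-c_R(m+1)/4}.
\]
By iteration, $\|\cM^jH\|_\infty\le e^{(m+1)/4}e^{-c_Rj/(48R)}$ for all $j\ge0$. Since $\cN(\cdot,e)\le\|\cdot\|_{\Lip}$ and $e^m\ll\|\sigma\|$, the theorem follows.\qed

\section{Sums and products of elements of small height}\label{sec:ring}

From here until Subsection~\ref{sub:final}, $\Gamma$ and $S\ni1$ denote the group of Theorem~\ref{thm:super} and a finite symmetric generating set. Let $\sfm$ be the uniform probability measure on $S$.

\subsection{Reductions}
It is standard that one may pass to a subgroup of finite index and lift to the simply connected cover of the Zariski closure; see \cite[\S2.3]{SG19}. That cover is $\Res_{\mathbb F/\Q}\mathbf H$, with $\mathbf H$ simply connected and absolutely almost simple over a number field $\mathbb F$. We now write $\cO=\cO_{\mathbb F}[1/q_0]$. Fix a smooth affine model $\mathcal H\subset\GL_{N}$ of $\mathbf H$ over $\cO$, for a new $N$ \cite[\S7.1]{BLR90}.

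By strong approximation \cite[Theorem 5.4]{Nor87}, after passing to finite index again we may assume the following. The group $\Gamma<\mathcal H(\cO)$ is Zariski dense in $\Res_{\mathbb F/\Q}\mathbf H$, and its closure $U=\prod_\fp U_\fp$ is a principal congruence subgroup of $\prod_\fp\mathcal H(\cO_\fp)$. We must show that $\sup\|\pi(\sfm)\|<1$, where $\pi$ runs over the nontrivial irreducible representations of $U$.

For a nonzero ideal $\fq\subset\cO$, let $U(\fq)<U$ be the kernel of reduction modulo $\fq$. Its index is at most $\Nm\fq^{N^2}$. The \emph{exponents} of $\fq$ are the positive exponents in its prime factorization. Let $\fh=\operatorname{Lie}\mathcal H$. If $\fb\mid\fa$, then $g\mapsto g-1$ defines an embedding
\begin{equation}\label{eq:layer}
U(\fa)/U(\fa\fb)\hookrightarrow\fa\fh/\fa\fb\fh.
\end{equation}
It turns conjugation into $\Ad$. We have $[U(\fa),U(\fa')]\subset U(\fa\fa')$, and commutators correspond to Lie brackets. By smoothness, \eqref{eq:layer} is onto at $\fp$ whenever $U_\fp$ contains the full congruence subgroup of level $\fa$.

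Let $E=\operatorname{End}_\cO(\fh)$. It is a free $\Z[1/q_0]$-module, of rank $f$ say, and $E_\Q=E\otimes\Q$ is a \emph{simple} $\Q$-algebra. By Zariski density and Burnside's theorem, $\Ad\Gamma$ spans $E_\Q$. Fix $\gamma_1,\dots,\gamma_f\in\Gamma$ and $D\in\N$ such that
\[
DE\subset\sum_i\Z[1/q_0]\Ad\gamma_i,\qquad D\fh\subset[\fh,\fh],
\]
and such that multiplication by $D$ on $\fh$ factors $\cO$-linearly through $\ad:\fh\to E$.

The next lemma is well known (compare \cite{HdS24}). We include a proof for our setting.

\begin{lemma}\label{lem:qr}
There exist $\kappa>0$ and constants $c_\fp>0$, equal to $1$ for almost all $\fp$, such that every irreducible representation $\pi$ of $U_\fp$ of exact level $\fp^j$ has $\dim\pi\ge c_\fp\Nm\fp^{\kappa j}$.
\end{lemma}

\begin{proof}
At any finite set of primes we may assume that $j$ is large. The case $j=1$ then follows from the Landazuri--Seitz bound \cite{LS74}. Let $j\ge2$, $i=\lfloor j/2\rfloor$ and $v=v_\fp(D)$.

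The restriction of $\pi$ to $U_\fp(\fp^{j-i})/U_\fp(\fp^j)\cong\fh/\fp^i\fh$ contains a character $\xi$ that is nontrivial on $\fp^{i-1}\fh$, together with its whole orbit. So the common stabilizer of the characters $\xi\circ\Ad\gamma_1,\dots,\xi\circ\Ad\gamma_f$ has index at most $(\dim\pi)^f$. For $g$ in this stabilizer, $\xi$ is trivial on $DE(\Ad g-1)\fh$, and so $\Ad g\equiv1\bmod\fp^{i-v}$. Hence $\Ad U_\fp$ has at most $(\dim\pi)^f$ elements modulo $\fp^{i-v}$.

On the other hand, if $g$ has exact level $\fp^l$ with $l>v$, then $\Ad g\equiv1+\ad(g-1)\bmod\fp^{2l}$, so $\Ad g\not\equiv1\bmod\fp^{l+v+1}$. Thus $\Ad U_\fp(\fp)$ has $\gg_\fp\Nm\fp^{i}$ elements modulo $\fp^{i-v}$. For almost all $\fp$ it has at least $\Nm\fp^{i-1}$, and $\Ad U_\fp$ has at least $\Nm\fp$ elements modulo $\fp$. The lemma follows.
\end{proof}

Call $\fp$ \emph{good} if $c_\fp=1$ and $U_\fp=\mathcal H(\cO_\fp)$. We use two further results.

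\begin{itemize}
\item[(G)] \cite{Gow08} If every nontrivial irreducible representation of a finite group has dimension at least $k$, then the product of any three subsets of density greater than $k^{-1/3}$ is the whole group.
\item[(SG)] \cite[Theorem 1]{SG19} For each $L$, the Cayley graphs of $\Gamma$ modulo the integers coprime to $q_0$ with all exponents at most $L$ are expanders. Hence there is $C_L$ such that, if all exponents of $\fq$ are at most $L$ and $j\ge C_L\log\Nm\fq$, the image of $\sfm^{*j}$ in $U/U(\fq)$ is at most twice the uniform measure.
\end{itemize}

\subsection{Large sets}
A symmetric set $A\subset\Gamma$ containing $1$ is \emph{$(Q,\delta)$-large} if $\sfm^{*2j}(A)\ge Q^{-\delta}$ for all $0\le j\le\delta^{-1}\log Q$. We say that a statement holds \emph{for all large $A$} if there are $\delta>0$ and $Q_0$, depending on the parameters already chosen, such that it holds for all $Q\ge Q_0$ and all $(Q,\delta)$-large $A$. We write $A^r$ for the set of products of $r$ elements of $A$.

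Fix a $\Z[1/q_0]$-basis of $E$. For $X\ge2$, say that $z\in E$ has \emph{height at most $X$} if, for some $i\ge0$ with $q_0^i\le X$, the coordinates of $q_0^iz$ are integers in $[-X,X]$. For $Y\subset E$, let $\langle Y\rangle_r$ be the set of sums of at most $r$ terms $\pm y_1\cdots y_i$ with $1\le i\le r$ and $y_1,\dots,y_i\in Y$.

Suppose the elements of $Y$ have height at most $X$. Then those of $\langle Y\rangle_r$ have height at most $X^{O_r(1)}$. If moreover $Y$ spans $E_\Q$, then a determinant bound shows that its $\Z[1/q_0]$-span has index at most $X^C$ in $E$. \emph{Invertible} will mean invertible in $E_\Q$. For invertible $z$ of height at most $X$, it follows that $zE$ and $Ez$ have index at most $X^C$.

\begin{lemma}\label{lem:short}
There is $C_1\in\N$ such that for every $a\in(0,1]$ and all large $A$ the following holds. The set $A(a)$ of elements of $A^3$ of word length at most $C_1a\log Q$ contains a subset whose image $Y(a)\subset E$ under $\Ad$ spans $E_\Q$ and consists of at least $Q^a$ elements of height at most $Q^{C_1a}$.
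\end{lemma}

\begin{proof}
Choose a prime $p\in[Q^a,2Q^a]$. By (SG), the elements of $A$ of word length $O(\log p)$ have density at least $\frac12Q^{-\delta}$ in $U/U(p\cO)$. If $\delta<a\kappa/4$, then by Lemma~\ref{lem:qr} and (G) their triple products cover this group. The image of this group under $\Ad$ has at least $p$ elements and spans $E/pE$. Finally, heights grow at most exponentially with word length.
\end{proof}

\subsection{The ring generated by a large set}
We will use the following observation twice. Let $y_1,\dots,y_f$ be a basis of $E_\Q$ and let $w\ne0$. By simplicity, the elements $y_iwy_j$ span $E_\Q$. The determinant of left multiplication is a nonzero polynomial of degree $f$ on $E_\Q$. So there are integers $0\le c_{ij}\le f$ such that
\begin{equation}\label{eq:invertible}
\sum_{i,j}c_{ij}\,y_iwy_j\quad\text{is invertible.}
\end{equation}

\begin{lemma}\label{lem:ratio}
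For every $K\in\N$ there is $r\in\N$ with the following property. Let $X\ge2$, and let $Y\subset E$ span $E_\Q$ and consist of at least $X$ elements of height at most $X^K$. Then for every integer $0\le x\le X^K$ there is an invertible $w$ such that $w,xw\in\langle Y\rangle_r$.
\end{lemma}

\begin{proof}
Call $x\in\Z$ \emph{$r$-reachable} if $w,xw\in\langle Y\rangle_r$ for some $w\ne0$. In that case $x+1$ is $2r$-reachable. Since $x$ is central, \eqref{eq:invertible} lets us take $w$ invertible at the cost of replacing $r$ by $Cr$.

We construct sets $Y_j\subset E$ with $\#Y_j\ge X^{2^j}$, and invertible $w_j$ with $w_jY_j\subset\langle Y\rangle_{r_j}$, where $r_j$ depends only on $j$. Start with $Y_0=Y$ and $w_0=1$. Given $Y_j$, consider the maps
\[
Y_j\times Y_j\to E,\qquad(y,y')\mapsto y+xy',\qquad0\le x\le X^K.
\]
If such a map is not injective, then $x(y_2-y_4)=y_3-y_1$ for some $y_1,\dots,y_4\in Y_j$ with $y_2\ne y_4$. Taking $w=w_j(y_2-y_4)$ shows that $x$ is $2r_j$-reachable. If none of the maps is injective, we stop.

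Otherwise let $x\ge1$ be least such that the map is injective, and put $Y_{j+1}=Y_j+xY_j$. Then $\#Y_{j+1}=(\#Y_j)^2$. Since $x-1$ is $2r_j$-reachable, there is an invertible $w$ with $w,xw\in\langle Y\rangle_{Cr_j}$. We may take $w_{j+1}=ww_j$, because $w_{j+1}Y_{j+1}=w(w_jY_j)+(xw)(w_jY_j)$.

After multiplication by a single power of $q_0$, the elements of $Y_j$ have integer coordinates bounded by $X^{2K}(1+X^K)^j$. Hence $X^{2^j}\le\#Y_j\le X^{CK(j+1)}$. So the construction stops after $O_K(1)$ steps, and then every $x\le X^K$ is $O_K(1)$-reachable.
\end{proof}

\begin{proposition}\label{prop:ring}
For every $\epsilon>0$ there are $L,r\in\N$ such that for all large $A$ the following holds. If $\Nm\fm\le Q$ and all exponents of $\fm$ are at least $L$, then $\langle\Ad A\rangle_r$ has density at least $Q^{-\epsilon}$ in $E/\fm E$.
\end{proposition}

\begin{proof}
It suffices to obtain the density $Q^{-C\epsilon}$, for $\epsilon<1$. We construct a base, then a set of digits, and then expand in that base. The constants $C,C_2$ below depend on neither $\epsilon$ nor $L$.

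\emph{Step 1: The base.} Write $\fm=\prod\fp^{m_\fp}$ and put $\fa=\prod\fp^{\lceil m_\fp/L\rceil}$. Then $\fm\mid\fa^L$ and $\#(E/\fa E)\le Q^{2f/L}$. So two distinct elements of $Y(3f/L)$ are congruent modulo $\fa E$. Applying \eqref{eq:invertible} to their difference gives an invertible $t\in\fa E\cap\langle Y(3f/L)\rangle_C$. It satisfies
\[
I:=[E:Et]\le Q^{C_2/L},\qquad Et^L\subset\fm E.
\]

\emph{Step 2: The digits.} Put $X=Q^{\epsilon/L}$, $Y=Y(\epsilon/L)$ and $K=C_1+\lceil C_2/\epsilon\rceil$. Then $I\le X^K$, and $K$ \emph{does not depend on $L$}. Choose a basis $y_1,\dots,y_f\in Y$ of $E_\Q$. For a tuple of integers $\mathbf x=(x_{hij})$ in $[0,I)$, define
\[
\Phi_{\mathbf x}(z_1,\dots,z_K)=\sum_{h=1}^K\sum_{i,j=1}^fx_{hij}\,y_iz_hy_j,\qquad z_1,\dots,z_K\in Y.
\]
Fix two distinct tuples $\mathbf z,\mathbf z'$, and choose $\mathbf x$ uniformly at random. Then $\Phi_{\mathbf x}(\mathbf z)-\Phi_{\mathbf x}(\mathbf z')$ is uniformly distributed on the subgroup of $E/Et$ generated by the elements $y_i(z_h-z_h')y_j$. These elements span $E_\Q$ and have height at most $X^C$. Every subgroup of $E/Et$ is a $\Z[1/q_0]$-submodule, so this subgroup has index at most $X^C$.

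The probability that $\mathbf z$ and $\mathbf z'$ collide modulo $Et$ is therefore at most $X^C/I$. There are at least $X^K\ge I$ tuples. So for some $\mathbf x$, two independent uniform tuples collide with probability at most $2X^C/I$. By Cauchy--Schwarz, the image $\mathcal D$ of this $\Phi_{\mathbf x}$ has density at least $(2X^C)^{-1}$ in $E/Et$.

Apply Lemma~\ref{lem:ratio} to each of the $Kf^2$ integers $x_{hij}$, and let $w$ be the product of the resulting invertible elements. Then $w$ and all $x_{hij}w$ lie in $\langle Y\rangle_{O_K(1)}$. Hence
\[
w\mathcal D\subset\langle Y\rangle_{O_K(1)},\qquad[E:wE]\le X^{O_K(1)}.
\]

\emph{Step 3: Expansion.} Choose digits in $\mathcal D$ that are distinct modulo $Et$. The sums $\sum_{j<L}d_jt^j$ formed with these digits are distinct modulo $Et^L$, as one sees by reducing modulo $Et$ and cancelling $t$ repeatedly. So they have density at least $(2X^C)^{-L}$ in $E/Et^L$, and hence also in $E/\fm E$.

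Left multiplication by $w$ sends these sums into $\langle\Ad A\rangle_r$, with $r$ depending only on $\epsilon$ and $L$. Its kernel on $E/\fm E$ has the same size as its cokernel, which is at most $[E:wE]$. So $\langle\Ad A\rangle_r$ has density at least
\[
2^{-L}Q^{-C\epsilon-O_K(1)\epsilon/L}.
\]
Now choose $L$ large in terms of $K$, and then $Q$ large.
\end{proof}

\section{Proof of Theorems~\ref{thm:super} and~\ref{thm:main} via expansion machinery}\label{sec:expansion}

\subsection{Large exponents}

\begin{lemma}\label{lem:bracket}
Let $s=\dim\mathbf H+2$. If $Y,Z\subset\fh/\fm\fh$ have density at least $\vartheta$, then the set of sums $\sum_{i=1}^s[y_i,z_i]$ with $y_i\in Y$ and $z_i\in Z$ has density $\gg\vartheta^{2s}$, uniformly in $\fm$.
\end{lemma}

\begin{proof}
It suffices to show that, for independent $y_i,z_i$ uniform in $\fh/\fm\fh$, the law of the sum is at most $C$ times the uniform measure. Let $\xi$ be a character, and let $\fd$ be the largest ideal with $\xi(\fd\fh)=1$. The Fourier coefficient of the law at $\xi$ is $[\fh:\fh_\xi]^{-s}$, where $\fh_\xi=\{y:\xi([y,\fh])=1\}$.

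If $\fb$ is the annihilator of the $\cO$-module $\fh/\fh_\xi$, then $\xi$ is trivial on $\fb[\fh,\fh]\supset D\fb\fh$. So $[\fh:\fh_\xi]\ge\Nm\fb\gg\Nm\fd$. Each $\fd$ occurs for at most $\Nm\fd^{s-2}$ characters. The sum of all Fourier coefficients is thus $\ll\sum_\fd\Nm\fd^{-2}\ll1$.
\end{proof}

\begin{proposition}\label{prop:deep}
For every $\tau>0$ there are $L,r\in\N$ such that for all large $A$ the following holds. If $\Nm\fq\le Q$ and all exponents of $\fq$ are at least $L$, then $A^r$ has density at least $Q^{-\tau}$ in $U/U(\fq)$.
\end{proposition}

\begin{proof}
Write $\fq=\prod\fp^{n_\fp}$. For a large integer $L_1\le L$, put $\fa=\prod\fp^{\lceil n_\fp/L_1\rceil}$, so that $\Nm\fa\le Q^{2/L_1}$. Two distinct elements of $A(3N^2/L_1)$ agree modulo $\fa$. Their quotient is an element $g\ne1$ of $A^6\cap U(\fa)$ of word length $O(L_1^{-1}\log Q)$.

Let $\fm$ be the part, at the primes dividing $\fq$, of the ideal generated by the entries of $g-1$. Then $\fa\mid\fm$, $\fq\mid\fm^{L_1}$ and $\Nm\fm\le Q^{C/L_1}$. Fix $L_1$ so that $\Nm\fm\le Q$ and $[U:U(\fm)]\le Q^{\tau/2}$.

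Using \eqref{eq:layer} and a generator of $\fm/\fm^2$, embed each layer $U(\fm^j)/U(\fm^{j+1})$ in $\fh/\fm\fh$. The image $v$ of $g$ in the first layer is nonzero modulo every prime dividing $\fm$. So the map $E/\fm E\to\fh/\fm\fh$, $z\mapsto zv$, is onto. If $z=\sum\pm\Ad a_i$, then $zv$ is the image of $\prod a_ig^{\pm1}a_i^{-1}$.

Let $\epsilon>0$. The exponents of $\fm$ are at least $L/L_1$, so Proposition~\ref{prop:ring} applies to $\fm$ if $L$ is large. It shows that $A^{r_1}\cap U(\fm)$ has image of density at least $Q^{-\epsilon}$ in $\fh/\fm\fh$, for a bounded $r_1$. Taking commutators and using Lemma~\ref{lem:bracket}, we find by induction that $A^{r_j}\cap U(\fm^j)$ has image of density at least $Q^{-O_j(\epsilon)}$.

Products of representatives from the layers $j=1,\dots,L_1-1$ are distinct modulo $\fm^{L_1}$. So a bounded power of $A$ has density at least $Q^{-\tau/2-O_{L_1}(\epsilon)}$ in $U/U(\fm^{L_1})$, and hence in $U/U(\fq)$. Take $\epsilon$ small in terms of $\tau$ and $L_1$.
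\end{proof}

\subsection{Arbitrary exponents}

\begin{lemma}\label{lem:product}
Let $G_1,\dots,G_k$ be finite groups. Suppose that any three subsets of $G_i$ of density at least $\vartheta_i$ have product $G_i$. For $Y\subset\prod_iG_i$, let $\mathcal I(Y)$ be the family of $I\subset\{1,\dots,k\}$ such that $YYY$ projects onto $\prod_{i\in I}G_i$. Then
\[
\dens(Y)\le\sum_{I\in\mathcal I(Y)}\prod_{i\notin I}\vartheta_i.
\]
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Let $Y'$ be the projection of $Y$ to the first $k-1$ factors, and let $Y''\subset Y'$ consist of the points whose fiber has density at least $\vartheta_k$. Then $\dens(Y)\le\dens(Y'')+\vartheta_k\dens(Y')$. If $I\in\mathcal I(Y'')$ then $I\cup\{k\}\in\mathcal I(Y)$, and if $I\in\mathcal I(Y')$ then $I\in\mathcal I(Y)$. The lemma follows by induction.
\end{proof}

\begin{proposition}\label{prop:all}
For every $\tau>0$ there is $r\in\N$ such that for all large $A$ and all $\fq$ with $\Nm\fq\le Q$, the set $A^r$ has density at least $Q^{-\tau}$ in $U/U(\fq)$.
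\end{proposition}

\begin{proof}
It suffices to obtain the density $Q^{-C\tau}$, for $\tau<1$. Let $L_0$ be the threshold given by Proposition~\ref{prop:deep}, and put $L_{i+1}=\lceil L_i/\tau\rceil$. For some $i\le1/\tau$, the part of $\fq$ with exponents in $[L_i,L_{i+1})$ has norm at most $Q^\tau$. Put $L=L_{i+1}$. Let $\fq_1$ be the part of $\fq$ at the good primes with exponent less than $L_i$. Let $\fq_2=\prod\fp^{n_\fp}$ be the part with exponents at least $L$, and put $\fa=\prod_{\fp\mid\fq_2}\fp^{\lceil n_\fp/L\rceil}$.

By (SG), $A$ has density at least $\frac12Q^{-\delta}$ modulo $\fq_1$. Since $[U:U(\fa)]\le Q^{C/L}$, the intersection of $A$ with some coset of $U(\fa)$ has density at least $Q^{-C/L}$ modulo $\fq_1$. Hence so does $Y=A^2\cap U(\fa)$.

Apply Lemma~\ref{lem:product} to the prime factors of $\fq_1$. By Lemma~\ref{lem:qr} and (G), we may take $\vartheta_\fp=\Nm\fp^{-\kappa/4}$. For large $Q$ there are at most $Q^{1/L}$ sets of prime factors. So there is a coprime factorization $\fq_1=\fq_3\fq_4$ such that $YYY$ covers $U/U(\fq_3)$ and $\prod_{\fp\mid\fq_4}\Nm\fp\le Q^{C/L}$. In particular $\Nm\fq_4\le Q^{CL_i/L}\le Q^{C\tau}$.

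The group $U/U(\fq_3)$ is perfect by Lemma~\ref{lem:qr}, and it has $\#S$ generators. By Nikolov--Segal \cite{NS07}, every element of the derived subgroup of a finite group with $k$ generators is a product of $O_k(1)$ commutators. Start from $YYY$, and $\lceil\log_2L\rceil$ times replace the current set by the set of products of that many commutators of its elements. The resulting set lies in a bounded power of $A$, still covers $U/U(\fq_3)$, and is contained in $U(\fa^L)\subset U(\fq_2)$.

Combining this with Proposition~\ref{prop:deep} for $\fq_2$, a bounded power of $A$ has density at least $Q^{-\tau}$ in $U/U(\fq_3)\times U/U(\fq_2)$. The remaining direct factor of $U/U(\fq)$ has order at most $Q^{C\tau}$ for large $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:super}}
We finish with the argument of Bourgain--Gamburd \cite{BG08}. It uses the weighted Balog--Szemer\'edi--Gowers lemma \cite[\S1.4]{Tao15}, which states the following. Let $\varrho$ be a symmetric probability measure on a finite group, with $\|\varrho*\varrho\|_2\ge K^{-1}\|\varrho\|_2$ and $K\ge2$. Then there are a symmetric set $A_0\ni1$ and an element $x$ such that
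\[
\varrho(xA_0)\ge K^{-C},\qquad\#(A_0^r)\le K^{Cr}\|\varrho\|_2^{-2}\quad\text{for all }r\ge1,
\]
with $C$ absolute.

Let $\pi$ be an irreducible representation of $U$ of exact level $\fq$, with $Q=\Nm\fq$ large. By Lemma~\ref{lem:qr}, $\dim\pi\gg Q^\kappa$. Put $\tau=\kappa/4$, and take $r$ and $\delta$ from Proposition~\ref{prop:all}. Let $\varrho_j$ be the image of $\sfm^{*j}$ in $U/U(\fq)$, and let $\delta'>0$ be small in terms of $\tau,r,\delta$.

Suppose that $j\ge\delta^{-1}\log Q$ and $\|\varrho_{2j}\|_2\ge Q^{-\delta'}\|\varrho_j\|_2$, and take $A_0$ as above. For each $i\le j$, some left translate of $A_0$ has $\varrho_i$-measure at least $Q^{-C\delta'}$. By symmetry, $\varrho_{2i}(A_0^2)\ge Q^{-2C\delta'}$. So the preimage of $A_0^2$ in $\Gamma$ is $(Q,\delta)$-large. Proposition~\ref{prop:all} gives $Q^{-\tau}[U:U(\fq)]\le Q^{2Cr\delta'}\|\varrho_j\|_2^{-2}$, and hence
\begin{equation}\label{eq:flat}
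[U:U(\fq)]\,\|\varrho_j\|_2^2\le Q^{2\tau}.
\end{equation}

We always have $Q^{-N^2}\le\|\varrho_j\|_2\le1$. So, starting from $j=\lceil\delta^{-1}\log Q\rceil$, the supposition holds after boundedly many doublings of $j$. Thus \eqref{eq:flat} holds for some $j\ll\log Q$. By Plancherel's formula,
\[
\dim\pi\cdot\|\pi(\sfm)\|^{2j}\le Q^{\kappa/2},
\]
and therefore $\|\pi(\sfm)\|\le1-c$. The finitely many remaining nontrivial $\pi$ satisfy $\|\pi(\sfm)\|<1$, because $1\in S$ and $\Gamma$ is dense in $U$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:final}
We return to the notation of the introduction. The group $\tilde\Gamma$ is finitely generated and Zariski dense in $\mathbf G$. Restriction of scalars embeds it in $\GL_{N[\K:\Q]}(\Z[1/q_0])$. Let $\mathbf L<\Res_{\K/\Q}\mathbf G$ be the identity component of its Zariski closure.

Over $\mathbb C$, the group $\Res_{\K/\Q}\mathbf G$ is the product of the Galois conjugates of $\mathbf G$, and $\mathbf L$ maps onto each factor. So the radical of $\mathbf L$ is trivial. The projection $\mathbf L\to\mathbf G$ is defined over $\R$ and is injective on $\mathbf L(\Q)$.

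Suppose that $\mathbf L$ were an almost direct product of nontrivial connected $\Q$-groups $\mathbf L_1$ and $\mathbf L_2$. Each $\mathbf L_i(\Q)$ is infinite, so their images would be commuting nontrivial connected normal $\R$-subgroups of $\mathbf G$. This is impossible, since $\mathfrak{so}(n,1)$ is a simple real Lie algebra for every $n\ge2$, including $n=3$. Hence $\mathbf L$ is almost $\Q$-simple, and Theorem~\ref{thm:super} applies to $\tilde\Gamma$.

Every nonzero ideal $\fq\subset\cO$ contains a positive integer $q$ coprime to $q_0$, and $\Gamma_\fq\backslash\Gamma$ is a quotient of $\tilde\Gamma\bmod q$. So $\inf_\fq\lambda(\Gamma_\fq)>0$, and Theorem~\ref{thm:covers} completes the proof.\qed

\end{document}
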